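\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\newtheorem{remark}{Remark}
\newtheorem{construction}{Construction}

\title{Disjoint Repair Groups via Mixed Characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A code of length $N$ has the $s$-Disjoint-Repair-Group Property ($s$-DRGP) if every symbol can be recovered from each of $s$ disjoint sets of other symbols. We study how little redundancy such a code can have. For $s=N^{1/4}$, Frank-Fischer, Guruswami and Wootters achieved $N^{0.714}$. This was later lowered to about $N^{0.702}$ for binary codes and $N^{0.646}$ over very large alphabets. We achieve redundancy $s^2N^{o(1)}$ for every $s$ and every alphabet, which is $N^{1/2+o(1)}$ at $s=N^{1/4}$. Our codes are nonlinear, and for $2\le s\le N^{1/4-\eps}$ they have less redundancy than any linear code can have. We also construct linear codes, over any field of fixed odd characteristic, with redundancy $O(\sqrt N)$ for all $s\le N^{1/18}$. This matches the known lower bound for linear codes, so in this range the order of the optimal linear redundancy is the same for all $s\ge2$.
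\end{abstract}

\section{Introduction}

An error-correcting code has \emph{locality} if a single symbol of a codeword can be reconstructed from a small part of the remaining symbols. Formally, a code of length $N$ over an alphabet $\Sigma$ is a set $\cC\subseteq\Sigma^N$. Its dimension is $K=\log_{|\Sigma|}|\cC|$ and its \emph{redundancy} is $N-K$. For any notion of locality, the basic problem is to determine how much redundancy it requires.

In distributed storage, one wants a symbol to remain available when a few servers are down or busy, and it is enough to have a few disjoint ways of reading it. Locally Correctable Codes (LCCs) must tolerate a constant fraction of errors, and this forces a very large number of disjoint ways of reading each symbol~\cite{KT00}. The $s$-Disjoint-Repair-Group Property ($s$-DRGP), which asks for $s$ disjoint ways, covers both situations. Frank-Fischer, Guruswami and Wootters~\cite{FGW17} proposed studying it for intermediate $s$. Their main theorem gives codes with $s\approx N^{1/4}$ and redundancy $O(N^{0.714})$.

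That result and its successors all give redundancy of the form $s^{\alpha}\sqrt N$ with $\alpha>1/2$. In this paper we show that the factor $\sqrt N$ is a consequence of linearity. We also show that, for linear codes with polynomially many repair groups, the factor $s^\alpha$ can sometimes be removed altogether.

\paragraph{Contributions.}
\begin{enumerate}
\item \textbf{Codes with redundancy $s^2N^{o(1)}$.} We construct such codes for every $s$ and every alphabet, including the binary one (Theorem~\ref{thm:main}). At $s=N^{1/4}$ the redundancy is $N^{1/2+o(1)}$. To our knowledge this improves on all earlier constructions, over any alphabet, for $2\le s\le N^{0.353}$. Since redundancy at least $s$ is necessary, the optimal redundancy is $N^{o(1)}$ exactly when $s=N^{o(1)}$.
\item \textbf{A separation between nonlinear and linear codes.} Linear codes with $s\ge2$ need redundancy $\Omega(\sqrt N)$, and our codes go below this for $s\le N^{1/4-\eps}$. The same separation holds for PIR codes (Remark~\ref{rem:pir}), which answers a question of Skachek~\cite{Ska16}.
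\item \textbf{Optimal linear codes for polynomially many repair groups.} In any fixed odd characteristic, we construct linear codes with redundancy $O(\sqrt N+s^9)$ (Theorem~\ref{thm:linear}). This is optimal up to a constant factor for $2\le s\le N^{1/18}$. Previously the optimal order was known only for constant $s$.
\end{enumerate}

\subsection{Background and related work}

We use the definition of~\cite{FGW17}, which does not assume linearity.

\begin{definition}
Let $\cC\subseteq\Sigma^N$ and let $i$ be a coordinate. A set $S$ of coordinates with $i\notin S$ is a \emph{repair group} for $i$ if $c_i$ is a function of $c|_S$ as $c$ ranges over $\cC$. The code has the \emph{$s$-DRGP} if every coordinate has $s$ pairwise disjoint repair groups.
\end{definition}

\begin{question}[\cite{FGW17}]\label{q:main}
How does the minimum redundancy of a length-$N$ code with the $s$-DRGP behave as a function of $s$ and $N$?
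\end{question}

Two codewords that differ at $i$ must also differ inside each repair group for $i$. The distance is therefore at least $s+1$, and the Singleton bound gives
\begin{equation}\label{eq:singleton}
N-K\ge s.
\end{equation}

\paragraph{Small $s$.}
For small $s$ the property is close to that of PIR codes~\cite{FVY15}, in which only the message symbols need disjoint recovery sets. That line of work gives redundancy $O(s\sqrt N)$. Rao and Vardy~\cite{RV16} and Wootters~\cite{Woo16} showed that $\sqrt N$ is the right order for linear codes with constant $s\ge2$. Their argument is short. Two disjoint repair groups for $i$ give two dual codewords whose coordinatewise product is a nonzero multiple of the $i$th unit vector. Products of pairs of dual codewords therefore span the whole space, so
\begin{equation}\label{eq:rv}
\binom{N-K+1}{2}\ge N\qquad\text{for every linear code with the $2$-DRGP.}
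\end{equation}
For the stronger notion of systematic linear batch codes, Li and Wootters~\cite{LW21} proved the lower bound $\Omega(\sqrt{sN})$. Theorem~\ref{thm:linear} shows that this bound does not extend to the $s$-DRGP.

Skachek~\cite{Ska16} asked whether nonlinear PIR or batch codes can outperform linear ones. Hollmann and Luha\"a\"ar~\cite{HL22} noted that no example was known for PIR codes. They suspected that linear codes are optimal among binary $3$-PIR codes of every dimension.

\paragraph{Large $s$.}
At $s=\sqrt N$, the lifted codes of Guo, Kopparty and Sudan~\cite{GKS13} have redundancy $O(N^{\log_43})$, about $N^{0.792}$. For larger $s$, see~\cite{AY19,HPPVY21}. We do not improve on these results.

\paragraph{Intermediate $s$.}
After~\cite{FGW17}, Li and Wootters~\cite{LW19} used lifted multiplicity codes to obtain redundancy $O(s^{\log_23-1}\sqrt N)$ for $s\le\sqrt N$, over alphabets of size $N^{\Theta(N/s^2)}$. Hastings, Kanne, Li and Wootters~\cite{HKLW20} obtained binary linear codes with redundancy $s^{\log_2(2-2^{-d})}\sqrt N$ for $s\approx N^{1/2d}$. At $s\approx N^{1/4}$ the results compare as follows.
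\begin{center}
\begin{tabular}{l|l|l}
Construction & Redundancy & Type of code\\\hline
Partially lifted codes~\cite{FGW17} & $N^{0.714}$ & linear, alphabet size about $\sqrt N$\\
Wedge-lifted codes~\cite{HKLW20} & $\approx N^{0.702}$ & linear, binary\\
Lifted multiplicity codes~\cite{LW19} & $\approx N^{0.646}$ & additive, alphabet size $N^{\Theta(\sqrt N)}$\\
Theorem~\ref{thm:main} & $N^{1/2+o(1)}$ & nonlinear, any alphabet
\end{tabular}
\end{center}

\subsection{Mixing characteristics, and our construction}\label{sec:mixing}

Our starting point is the Ramsey graph of Frankl and Wilson~\cite{FW81}. Alon~\cite{Alo98} used the fact that such a graph and its complement have low-dimensional representations over two \emph{different} fields. Lubetzky and Stav~\cite{LS09} used the same fact to show that nonlinear index codes can be far shorter than linear ones. For $s=2$ their idea already gives what we need.

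Index the coordinates of a binary word $c$ by $\{0,1\}^n$, and let $p$ be prime. Modulo $p$, the indicator that $y$ is at Hamming distance divisible by $p$ from $x$ is a polynomial in $y$ of degree less than $p$. Suppose that we know $\sum_y\mu(y)c(y)\bmod p$ for all monomials $\mu$ of degree less than $p$. Then we can recover $c(x)$ from the other positions whose distance from $x$ is divisible by $p$. Two primes slightly larger than $\sqrt n$ give disjoint sets of positions. Fixing the sums for both primes gives a code with the $2$-DRGP and redundancy $2^{O(\sqrt n\log n)}=N^{o(1)}$. The bound~\eqref{eq:rv} does not apply, because the two checks live in different fields and cannot be multiplied.

This saves nothing once $p>n$, so using one prime per repair group gives fewer than $\log N$ groups. Our main task is to make a few primes serve polynomially many groups. To do so, we write each symbol as a sum of parities of structured sets, and then repair those \emph{parities} by the method above. The sets are chosen so that different repair groups use disjoint sets whenever they use the same prime.

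\paragraph{Outline.}
Section~\ref{sec:overview} sets up notation and states the two main theorems. Section~\ref{sec:framework} reduces the first to the construction of an object that we call a splitting, and Section~\ref{sec:inst} constructs splittings. Section~\ref{sec:linear} gives the linear codes and can be read independently of Sections~\ref{sec:framework} and~\ref{sec:inst}.

\section{Technical Overview}\label{sec:overview}

\subsection{Notation and basic definitions}

Logarithms are base $2$, and $[m]=\{1,\dots,m\}$. We index the $s$ repair groups by \emph{colors} $a$. We write $\oplus$ for the symmetric difference of sets; Cartesian products distribute over it. In a product such as $U\times\{0\}$, the zero vector has whatever length is needed. The space $\F_2^0$ consists of a single point.

\begin{definition}
A set $U\subseteq\F_2^\ell$ has \emph{width at most $\omega$} if it is a union, possibly empty, of cosets of a subspace of codimension at most $\omega$.
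\end{definition}

Every subset of $\F_2^\ell$ has width at most $\ell$. The width of $U\times U'$ is at most the sum of the widths of $U$ and $U'$.

A \emph{word} is a function $c:\F_2^n\to\{0,1\}$. Its \emph{parity} on a set $U$ is $c[U]=\sum_{x\in U}c(x)\bmod 2$.

\begin{definition}
Let $U,R\subseteq\F_2^n$. We say that $U$ is \emph{recoverable from $R$ with $\beta$ bits} if there is a function $h$ on words, taking at most $2^\beta$ values, with the following property. For every $x\in\F_2^n$, the parity $c[x+U]$ is determined by $h(c)$ and $c|_{x+R}$. We call $h$ the \emph{hash}.
\end{definition}

If each $U_j$ is recoverable from $R_j$ with $\beta_j$ bits, then $\bigoplus_jU_j$ is recoverable from $\bigcup_jR_j$ with $\sum_j\beta_j$ bits, by using all the hashes together.

\subsection{From hashes to codes}

When $U=\{0\}$, the hash is an index code in the sense of~\cite{BBJK11}. Taking a large fiber of an index code is a standard way to get a code with prescribed repair groups; see~\cite{Maz15}.

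\begin{observation}\label{obs:key}
Let $s<N\le2^n$. Suppose that $R_1,\dots,R_s\subseteq\F_2^n\setminus\{0\}$ are pairwise disjoint, and that $\{0\}$ is recoverable from each of them with $\beta$ bits. Then over any finite alphabet $\Sigma$ with $|\Sigma|\ge2$, there is a code of length $N$ with the $s$-DRGP and redundancy at most $2s\beta$.
\end{observation}

\begin{proof}
Fix $I\subseteq\F_2^n$ of size $N$, and embed $\Sigma$ in $\{0,1\}^t$ with $t=\lceil\log|\Sigma|\rceil$. An element of $\Sigma^I$ then gives $t$ words, which we extend by zero outside $I$. Applying the $s$ hashes to these $t$ words has at most $2^{st\beta}\le|\Sigma|^{2s\beta}$ outcomes. Let $\cC$ be the preimage of the most common outcome. The hash values are constant on $\cC$, so the sets $(x+R_a)\cap I$ are disjoint repair groups for $x\in I$.\footnote{If one of these sets is empty, then the symbol at $x$ is constant on $\cC$, and any $s$ other coordinates serve as singleton repair groups.}
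\end{proof}

We will find such sets with $\beta=sN^{o(1)}$ in two steps. First, for each color we write $\{0\}$ as a symmetric difference of $N^{o(1)}$ \emph{pieces}, each of width at most $\log s+o(n)$. Every piece has a \emph{type}. Pieces of the same type are disjoint for different colors, unless their parities are cheap enough to store outright.

Second, we make pieces of different types distinguishable. We extend each piece by a block of coordinates that encodes a polynomial having the type as a root. This leaves only a few candidates for the type, and the choice of prime in the Frankl--Wilson repair records which candidate is correct.\footnote{Using a very short Ramsey-type output to select from a list of candidates resembles the way Gabizon and Shaltiel~\cite{GS12} lengthen the output of zero-error dispersers.} The result is our main theorem.

\begin{theorem}\label{thm:main}
Let $N\ge4$ and $1\le s<N$, and let $\Sigma$ be any finite alphabet with at least two symbols. There is a code $\cC\subseteq\Sigma^N$ with the $s$-DRGP and
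\[ N-K\le s^2\cdot2^{O\left((\log N)^{4/5}\log\log N\right)}, \]
where the implied constant is absolute. In particular, for $s\le N^{1/4}$ the redundancy is at most $N^{1/2+o(1)}$.
\end{theorem}

\begin{remark}[PIR codes]\label{rem:pir}
The hashes are explicit; only the choice of fiber in Observation~\ref{obs:key} is not. We can instead encode an $N$-bit message $c$ as $(c,h_1(c),\dots,h_s(c))$. Each message bit then has $s+1$ disjoint recovery sets: the bit itself, and for each $a$ the bits of $h_a(c)$ together with the $a$th repair group. This is a binary $(s+1)$-PIR code, as defined in~\cite{HL22}, with redundancy $s^2N^{o(1)}$. Linear $3$-PIR codes need redundancy $\Omega(\sqrt N)$~\cite{RV16}. So the suspicion in~\cite{HL22} that linear $3$-PIR codes are optimal fails in all sufficiently large dimensions.
\end{remark}

For linear codes we cannot go below $\sqrt N$, but we can arrange that the expensive parity checks are shared by all the colors.

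\begin{theorem}\label{thm:linear}
Let $\F$ be a field of odd characteristic $p$, and let $1\le s<N$. There is a linear code $\cC\subseteq\F^N$ with the $s$-DRGP and
\[ N-K=O_p\big(\sqrt N+s^9\big). \]
By~\eqref{eq:rv}, the optimal redundancy of linear codes over $\F$ is therefore $\Theta_p(\sqrt N)$ for $2\le s\le N^{1/18}$.
\end{theorem}

\subsection{Discussion and open questions}

Theorem~\ref{thm:main} and~\eqref{eq:singleton} place the answer to Question~\ref{q:main} between $s$ and $s^2N^{o(1)}$. We have not determined the exponent of $s$. The exponent $2$ is optimal for constructions based on Observation~\ref{obs:key}, as we show in Proposition~\ref{prop:limit}. It is not optimal for all codes at $s=\sqrt N$, where lifted codes have redundancy $O(s^{\log3})$. Is $sN^{o(1)}$ achievable?

The codes of~\cite{FGW17} are linear, and those of Theorem~\ref{thm:main} are not. Among \emph{linear} codes at $s=N^{1/4}$, we do not improve on~\cite{HKLW20}. We have no reason to think that the exponent $1/18$ in Theorem~\ref{thm:linear} is the true threshold. Its proof also divides by $2$, and we do not know whether the theorem holds in characteristic $2$.

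\section{Framework}\label{sec:framework}

The following definition describes the output of the first step above.

\begin{definition}\label{def:split}
A \emph{splitting} of $\F_2^n$ for a set $\cA$ of colors consists of a finite set $\Gamma$ of types, a length $\ell(\sigma)\in\{0,\dots,n\}$ for each $\sigma\in\Gamma$, and sets $Q_{a,\sigma}\subseteq\F_2^{\ell(\sigma)}$ for $a\in\cA$ and $\sigma\in\Gamma$, such that:
\begin{enumerate}[label=(\alph*)]
\item for every $a$, we have $\{0\}=\bigoplus_{\sigma\in\Gamma}\big(Q_{a,\sigma}\times\{0\}\big)$ in $\F_2^n$; and
\item if $\ell(\sigma)<n$ and $a\ne a'$, then $Q_{a,\sigma}\cap Q_{a',\sigma}=\emptyset$.
\end{enumerate}
The width of the splitting is the largest width of a set $Q_{a,\sigma}$.
\end{definition}

The rest of this section proves that a splitting with few types gives the sets needed in Observation~\ref{obs:key}.

\begin{theorem}\label{thm:frame}
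Let $w\ge2$ and $\tau\ge w^3$ be integers, and let $n=w^5$. Suppose that $\F_2^n$ has a splitting for $\cA$ with width at most $\omega$ and at most $2^\tau$ types. Then there are pairwise disjoint sets $R_a\subseteq\F_2^n\setminus\{0\}$, for $a\in\cA$, such that $\{0\}$ is recoverable from each $R_a$ with $2^{\omega+O(w\tau)}$ bits.
\end{theorem}

\subsection{Basic setup: Hamming weights modulo primes}

Let $d=w^4$, and view a vector in $\F_2^n$ as $w$ blocks of length $d$. For a prime $p$, let
\[ Z_p=\{z\in\F_2^d:\text{the Hamming weight of $z$ is divisible by $p$}\}. \]
A nonzero block has weight between $1$ and $w^4$, so
\begin{equation}\label{eq:primes}
Z_p\cap Z_{p'}=\{0\}\qquad\text{for distinct primes }p,p'>w^2.
\end{equation}
The next lemma applies the Frankl--Wilson argument to parities in place of individual symbols.

\begin{lemma}\label{lem:fw}
Let $p$ be prime, let $0\le u\le w$, and let $V\subseteq\F_2^{ud}$ have width at most $\nu$. Then $V\times\{0\}$ is recoverable from $V\times\big(Z_p^{\,w-u}\setminus\{0\}\big)$ with $2^\nu(n+1)^{wp}\log p$ bits.
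\end{lemma}

\begin{proof}
Let $V$ be a union of cosets of a subspace $Y$ of codimension at most $\nu$. For a coset $C$ of $Y$ and for $y\in\{0,1\}^{(w-u)d}$, let $e_C(y)=c[C\times\{y\}]$. We regard this as an integer in $\{0,1\}$. The hash consists of the residues
\[ \sum_y\mu(y)\,e_C(y)\bmod p, \]
for all cosets $C$ and all multilinear monomials $\mu$ of degree at most $wp$. There are at most $2^\nu(n+1)^{wp}$ of these.

Fix $x=(x',x'')$ with $x'\in\F_2^{ud}$. The set $x'+V$ is a union of cosets $C$ of $Y$, so it suffices to find $e_C(x'')$ for each of them. Let $\Delta_v(y)$ be the Hamming distance between the $v$th blocks of $x''$ and $y$. This is an affine function of the bits of $y$ with integer coefficients. By Fermat's little theorem,
\[ \Phi(y)=\prod_{v=1}^{w-u}\big(1-\Delta_v(y)^{p-1}\big) \]
is congruent modulo $p$ to the indicator function of $x''+Z_p^{\,w-u}$. On $0/1$ inputs, $\Phi$ agrees with a multilinear integer polynomial of degree at most $wp$. Hence the hash determines
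\[ e_C(x'')+\sum_{z\in Z_p^{\,w-u}\setminus\{0\}}e_C(x''+z)\pmod p. \]
Each term $e_C(x''+z)$ is the parity of $c$ on $C\times\{x''+z\}$, and we are allowed to read those positions. This gives $e_C(x'')$ modulo $p$, which determines it because it is $0$ or $1$.
\end{proof}

When $u=w$, the set $Z_p^{\,0}\setminus\{0\}$ is empty, so nothing is read and the parities are simply stored.

\subsection{Separating the types}

\begin{proof}[Proof of Theorem~\ref{thm:frame}]
Identify the types with distinct elements of $\F_{2^\tau}$, and fix an ordering of this field. Since $w\tau\ge d$, there is an injective $\F_2$-linear map that sends each block $z\in\F_2^d$ to a polynomial $z(X)$ over $\F_{2^\tau}$ of degree less than $w$. For a type $\sigma$ and for $\kappa\in[w]$, define
\[ P_\sigma=\{z:z(\sigma)=0\},\qquad P_{\sigma,\kappa}=\{z\ne0:\sigma\text{ is the $\kappa$th smallest root of $z(X)$ in }\F_{2^\tau}\}. \]
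Then $P_\sigma$ has width at most $\tau$, and the sets $P_{\sigma,\kappa}$ partition $P_\sigma\setminus\{0\}$. For fixed $\kappa$, the sets $P_{\sigma,\kappa}$ are disjoint for different $\sigma$.

Choose distinct primes $p(u,\kappa)>w^2$, one for each $(u,\kappa)\in[w]^2$. We can take them among the first $2w^2$ primes, so they are $O(w^2\log w)$ by Chebyshev's bound.

\emph{The pieces.} For a type $\sigma$, let $u_\sigma=\lceil\ell(\sigma)/d\rceil$. Pad $Q_{a,\sigma}$ with zeros to get $Q'_{a,\sigma}\subseteq\F_2^{u_\sigma d}$. For $u_\sigma<u\le w$ and $\kappa\in[w]$, let
\[ V_{a,\sigma}=Q'_{a,\sigma}\times P_\sigma^{\,w-u_\sigma}\subseteq\F_2^n,\qquad V_{a,\sigma,u,\kappa}=Q'_{a,\sigma}\times P_\sigma^{\,u-u_\sigma-1}\times P_{\sigma,\kappa}\subseteq\F_2^{ud}. \]
Classify the nonzero elements of $P_\sigma^{\,w-u_\sigma}$ by their last nonzero block. This shows that $V_{a,\sigma}$ is the disjoint union of $Q_{a,\sigma}\times\{0\}$ and the sets $V_{a,\sigma,u,\kappa}\times\{0\}$. By Definition~\ref{def:split}(a),
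\begin{equation}\label{eq:pieces}
\{0\}=\bigoplus_{\sigma}\Big(V_{a,\sigma}\oplus\bigoplus_{u,\kappa}\big(V_{a,\sigma,u,\kappa}\times\{0\}\big)\Big).
\end{equation}
There are at most $2^\tau(w^2+1)$ pieces here, and each set $V_{a,\sigma}$ or $V_{a,\sigma,u,\kappa}$ has width at most $\omega+2d+w\tau\le\omega+3w\tau$.

\emph{Recovery.} Apply Lemma~\ref{lem:fw} to $V_{a,\sigma,u,\kappa}$ with the prime $p(u,\kappa)$. Apply it to $V_{a,\sigma}$ with $u=w$ and $p=2$, so that nothing is read. By~\eqref{eq:pieces}, $\{0\}$ is recoverable from
\[ R_a=\bigcup_{\sigma,u,\kappa}V_{a,\sigma,u,\kappa}\times\big(Z_{p(u,\kappa)}^{\,w-u}\setminus\{0\}\big), \]
and this set does not contain $0$. For each prime that we use, $(n+1)^{wp}\log p\le2^{O(w^3\log^2w)}\le2^{O(w\tau)}$. So the total number of bits is $2^{\omega+O(w\tau)}$.

\emph{Disjointness.} Suppose that $z=(z_1,\dots,z_w)$ lies in the term of $R_a$ indexed by $(\sigma,u,\kappa)$, and also in the term of $R_{a'}$ indexed by $(\sigma',u',\kappa')$. Let $z_v$ be the last nonzero block of $z$. Then $v>u$ and $v>u'$, so $z_v$ lies in both $Z_{p(u,\kappa)}$ and $Z_{p(u',\kappa')}$. By~\eqref{eq:primes}, $(u,\kappa)=(u',\kappa')$. It follows that $z_u\in P_{\sigma,\kappa}\cap P_{\sigma',\kappa}$, so $\sigma=\sigma'$. Finally, the first $\ell(\sigma)$ bits of $z$ lie in $Q_{a,\sigma}\cap Q_{a',\sigma}$, and $\ell(\sigma)\le u_\sigma d<n$. Definition~\ref{def:split}(b) now gives $a=a'$.
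\end{proof}

\section{Instantiations}\label{sec:inst}

\subsection{The case of few colors}\label{sec:few}

There is a \emph{trivial splitting}, of width $0$, with one type for each color. Take $\Gamma=\cA$ and $\ell(\sigma)=0$. Let $Q_{a,\sigma}$ be the single point of $\F_2^0$ if $\sigma=a$, and empty otherwise. With Theorem~\ref{thm:frame} and Observation~\ref{obs:key}, this already gives redundancy $N^{o(1)}$ for $\log s\le(\log N)^{3/5}$. For polynomially many colors it has far too many types, so we need to trade types for width.

\subsection{Many colors: proof of Theorem~\ref{thm:main}}

We take the colors to be vectors over $\F_{2^b}$ and identify them one coordinate at a time. Each step imposes one linear equation, which costs about $b$ in width. In exchange, the step either identifies $b$ bits of the color or uses up many coordinates of $\F_2^n$.

\begin{lemma}\label{lem:split}
Let $b,w\ge1$ and $n,k\ge0$ be integers. There is a splitting of $\F_2^n$ for the colors $\F_{2^b}^k$ that has at most $2^{bw}(n+1)^k$ types and has width at most
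\[ \omega(n,k)=k(b+1)+\frac nw+(w+1)b. \]
\end{lemma}

\begin{proof}
We use induction on $n$, for all $k$ at once. If $k<w$, use the trivial splitting, which has $2^{bk}\le2^{bw}$ types. If $n<(w+1)b$, use a single type $\sigma$ with $\ell(\sigma)=n$ and $Q_{a,\sigma}=\{0\}$. This has width at most $n$, and condition (b) is vacuous.

Now assume that $k\ge w$ and $n\ge(w+1)b$. Using an $\F_2$-basis of $\F_{2^b}$, read the first $(w+1)b$ bits of a vector as field elements $y,x_1,\dots,x_w$, in that order. For a color $a=(a_1,\dots,a_k)$ and for $j\in[wb]$, define
\begin{align*}
C_a&=\{(y,x_1,\dots,x_w):y=a_1x_1+\dots+a_wx_w\}\subseteq\F_2^{(w+1)b},\\
D_{a,j}&=\{v\in\F_2^{b+j}:\text{the last bit of $v$ is $1$, and }(v,0)\in C_a\}.
\end{align*}
The set $C_a$ has width at most $b$, and $D_{a,j}$ has width at most $b+1$. In a nonzero element of $C_a$ some $x_i$ is nonzero, so the last nonzero bit comes after the first $b$ bits. Hence
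\begin{equation}\label{eq:step}
\{0\}=C_a\oplus\bigoplus_{j=1}^{wb}\big(D_{a,j}\times\{0\}\big).
\end{equation}
Let $a^{(j)}\in\F_{2^b}^{k-1}$ be $a$ with coordinate $i=\lceil j/b\rceil$ deleted. Every element of $D_{a,j}$ has $x_i\ne0$, so the equation defining $C_a$ can be solved for $a_i$. Therefore
\begin{equation}\label{eq:identify}
D_{a,j}\cap D_{a',j}\ne\emptyset\ \text{ and }\ a^{(j)}=a'^{(j)}\quad\Longrightarrow\quad a=a'.
\end{equation}

By induction, take a splitting $(\Gamma_0,Q^0)$ with parameters $(n-(w+1)b,\,k)$. For each $j\in[wb]$, take a splitting $(\Gamma_j,Q^j)$ with parameters $(n-b-j,\,k-1)$. Let $\Gamma$ be the disjoint union of $\Gamma_0,\dots,\Gamma_{wb}$, and set
\[ Q_{a,\sigma}=\begin{cases}C_a\times Q^0_{a,\sigma}&\text{if }\sigma\in\Gamma_0,\\ D_{a,j}\times Q^j_{a^{(j)},\sigma}&\text{if }\sigma\in\Gamma_j,\ j\ge1.\end{cases} \]
The length of $\sigma$ increases by $(w+1)b$ in the first case and by $b+j$ in the second.

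Condition (a) follows from~\eqref{eq:step} and from condition (a) for the smaller splittings. For (b), note that a type of length less than $n$ also has less than full length in its smaller splitting. For $\sigma\in\Gamma_0$, condition (b) is then inherited directly. For $\sigma\in\Gamma_j$ with $j\geq1$, a common point of $Q_{a,\sigma}$ and $Q_{a',\sigma}$ forces $a^{(j)}=a'^{(j)}$ by induction, and then $a=a'$ by~\eqref{eq:identify}.

The width bound holds because
\[ b+\omega(n-(w+1)b,\,k)\le\omega(n,k)\qquad\text{and}\qquad b+1+\omega(n-b-j,\,k-1)\le\omega(n,k). \]
Finally,
\[ |\Gamma|\le2^{bw}\Big((n+1-(w+1)b)^k+wb\,(n+1)^{k-1}\Big)\le2^{bw}(n+1)^k.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose
\[ w=\lceil(\log N)^{1/5}\rceil,\qquad n=w^5,\qquad b=w^2,\qquad k=\lceil(\log s)/b\rceil. \]
Then $w\ge2$, $N\le2^n$ and $k\le w^3$, and $\F_{2^b}^k$ contains at least $s$ colors. Lemma~\ref{lem:split} gives a splitting of width at most
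\[ kb+k+w^4+(w+1)w^2\le\log s+O(w^4). \]
It has at most $(2n+2)^{w^3}\le2^\tau$ types, where $\tau=w^3\lceil\log(2n+2)\rceil=O(w^3\log w)$. By Theorem~\ref{thm:frame}, the hypothesis of Observation~\ref{obs:key} holds with $\beta=s\cdot2^{O(w^4\log w)}$. The resulting code has redundancy at most $s^2\cdot2^{O(w^4\log w)}$, which is the claimed bound.
\end{proof}

\subsection{Limits of the framework}

The hash lengths above are optimal up to the factor $N^{o(1)}$. To do substantially better, the colors would have to share their hashes. The proof is the acyclic-subgraph bound of~\cite{BBJK11}.

\begin{proposition}\label{prop:limit}
Let $s\le2^n$ and let $R_1,\dots,R_s\subseteq\F_2^n\setminus\{0\}$ be pairwise disjoint. If $\{0\}$ is recoverable from $R_a$ with $\beta_a$ bits for each $a$, then $\sum_a\beta_a\ge s^2/2$.
\end{proposition}

\begin{proof}
Fix $a$ and order $\F_2^n$ uniformly at random. Let $I$ be the set of points $x$ that come after every point of $x+R_a$. Its expected size is $2^n/(1+|R_a|)$. A word supported on $I$ can be decoded from its hash, one position at a time in this order. Hence $\beta_a\ge2^n/(1+|R_a|)$. Since $\sum_a(1+|R_a|)\le2^{n+1}$, the result follows from the Cauchy--Schwarz inequality.
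\end{proof}

\section{Linear Codes}\label{sec:linear}

In this section we prove Theorem~\ref{thm:linear}. Fix a field $\F$ of odd characteristic $p$. We identify a set with its $\F$-valued indicator function, and we write $\delta$ for the indicator of $\{0\}$.

Let $G$ be a finite abelian group. The \emph{cost} of a family of functions $G\to\F$ is the dimension of the space spanned by all their translates. The cost of a subgroup is its index. Cost is subadditive under unions of families, and taking linear combinations does not increase it.

\begin{observation}\label{obs:linear}
Let $f_1,\dots,f_s:G\to\F$ satisfy $f_a(0)\ne0$, and suppose that their supports pairwise meet only at $0$. Then for $s<N\le|G|$ there is a linear code of length $N$ with the $s$-DRGP whose redundancy is at most the cost of $\{f_1,\dots,f_s\}$.
\end{observation}

\begin{proof}
Take the functions $c:G\to\F$ that vanish outside a fixed set of $N$ points and satisfy $\sum_vf_a(v)c(x+v)=0$ for all $x$ and $a$. The equation indexed by $(x,a)$ gives the $a$th repair group for $x$.
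\end{proof}

Taking the $f_a$ to be lines in a plane gives cost at most $s\sqrt{|G|}$. In our construction, the parts of $f_a$ of cost about $\sqrt{|G|}$ will come from one space shared by all colors, and the remaining parts will cost $O_p(\sqrt{|G|}/s)$ per color. Sharing makes the supports overlap, and we remove the overlaps with cheap correction terms. This is loosely modeled on the Whitney trick in topology, which removes intersections whose signed count is zero.

Let $m=(p+1)/2$, so that $m=1/2$ in $\F$, and let $M=m^2$. Let $q\ge2s+M$ be a power of $2$. Our group is $G=T\times W$, where $|T|=q^6$ and $|W|=q^{12}$. Throughout, a \emph{line} is a one-dimensional subspace. The colors are the elements of a set $\cA\subseteq\F_q$ of size $s$.

\subsection{The group $W$}

Let $W=\F_{q^3}^2\times\F_{q^3}^2$. In the plane $\F_{q^3}^2$, choose distinct lines $A_1,\dots,A_m$, $B$, and $\Lambda_a$ for $a\in\cA$. Let $S_1,\dots,S_M$ be the subspaces $A_i\times A_j$ of $W$, and let $H_a=\Lambda_a\times\Lambda_a$. All of these have index $q^6$. Each $H_a$ meets every $S_k$, and every other $H_b$, only at $0$. Define
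\[ \gamma=\sum_{i=1}^mA_i,\qquad\psi=\tfrac12(mB-\gamma), \]
\[ g(v_1,v_2)=\gamma(v_1)\gamma(v_2)=\sum_{k=1}^MS_k(v_1,v_2),\qquad\Psi(v_1,v_2)=\psi(v_1)+\psi(v_2). \]
The function $\Psi$ is a combination of $2(m+1)$ subgroups of index $q^3$, so it is much cheaper than $g$. The next claim says that adding it to $g$ moves $g$ off its own support, except at $0$.

\begin{claim}\label{claim:move}
For distinct colors $a$ and $b$, the function $\frac14H_b-g-\Psi$ vanishes on $H_a\cup S_1\cup\dots\cup S_M$.
\end{claim}

\begin{proof}
We have $\gamma(0)=1/2$ and $\psi(0)=0$, so the value at $0$ is $\frac14-\frac14=0$. At any other point $(v_1,v_2)$ of the union, $H_b$ vanishes, so we must check that $g+\Psi$ does too.

On $A_i\setminus\{0\}$ we have $\gamma=1$ and $\psi=-1/2$. So on $A_i\times A_j$, the value of $g+\Psi$ is $1-\frac12-\frac12=0$ if $v_1$ and $v_2$ are both nonzero. It is $\frac12-\frac12=0$ if exactly one of them is nonzero. On $H_a\setminus\{0\}$ we have $\psi(v_1)=\psi(v_2)=0$, and at least one of $\gamma(v_1),\gamma(v_2)$ is zero.
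\end{proof}

Each quotient $W/S_k$ is a plane over $\F_{q^3}$. Choose $s$ distinct lines in it, and let $\widetilde S_{k,a}$, for $a\in\cA$, be their preimages in $W$. These have index $q^3$. For fixed $k$, the sets $\widetilde S_{k,a}\setminus S_k$ are pairwise disjoint.

\subsection{The group $T$}

Let $T$ be the group of polynomials $z(X)$ of degree at most $2$ with coefficients in $\F_q^2$. A nonzero $z\in T$ has at most two roots in $\F_q$. Choose distinct $\theta_0,\dots,\theta_M\in\F_q\setminus\cA$. In the plane $\F_q^2$, choose $2s+M$ distinct lines: $L_a$ and $U_a$ for $a\in\cA$, and $E_k$ for $k\in[M]$. Define the subgroups
\begin{align*}
P_a&=\{z:z(a)=0\},\\
J_k&=\{\lambda(X-\theta_0)(X-\theta_k):\lambda\in\F_q^2\},\\
J_{k,a}&=\{\lambda(X-\theta_0)(X-\theta_k):\lambda\in U_a\}.
\end{align*}
Their indices are $q^2$, $q^4$ and $q^5$ respectively, and distinct $J_k$ meet only at $0$. Writing $\pi=z(\theta_0)$ and $\xi_k=z(\theta_k)$, define
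\begin{equation}\label{eq:u}
u_{a,k}(z)=U_a(\xi_k)\big(L_a(\pi)-E_k(\pi)\big)+\delta(\xi_k)E_k(\pi).
\end{equation}
This is a combination of two subgroups of index $q^2$ and one subgroup of index $q^3$, and the last does not depend on $a$. Its values are
\begin{equation}\label{eq:uvalues}
u_{a,k}(z)=\begin{cases}\delta(\xi_k)&\text{if }\pi=0,\\ U_a(\xi_k)&\text{if }\pi\in L_a\setminus\{0\},\\ \delta(\xi_k)-U_a(\xi_k)&\text{if }\pi\in E_k\setminus\{0\},\\ 0&\text{otherwise.}\end{cases}
\end{equation}

Let $T'=T\setminus\bigcup_kJ_k$. For $z\in T'$, call a color $a$ \emph{loaded} if $u_{a,k}(z)\ne0$ for some $k$. Call it \emph{active} if it is loaded or $z(a)=0$.

\begin{claim}\label{claim:active}
At any $z\in T'$, at most two colors are active and at most one is loaded.
\end{claim}

\begin{proof}
If $\pi=0$, then every $\xi_k$ is nonzero because $z\notin J_k$, so no color is loaded. If $\pi\ne0$, then $\pi$ lies on exactly one line. By~\eqref{eq:uvalues}, if this line is $L_a$ then only $a$ can be loaded. If it is $E_k$, then only a color $a$ with $\xi_k\in U_a\setminus\{0\}$ can be loaded, and there is at most one such color. If it is any other line, no color is loaded.

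It remains to show that no color is loaded when two colors $a,b$ are both roots of $z$. In that case $z=\lambda(X-a)(X-b)$ with $\lambda\ne0$. So $\pi$ and all the $\xi_k$ are nonzero multiples of $\lambda$, and they lie on the same line. But for a color $a'$ to be loaded, we need $\xi_k\in U_{a'}$ and $\pi\in L_{a'}\cup E_k$ for some $k$. This is impossible, because $U_{a'}$ differs from both $L_{a'}$ and $E_k$.
\end{proof}

At each $z\in T'$ with two active colors, choose an active color $b$ that is not loaded, and set $\chi_b(z)=1$. Set $\chi_a(z)=0$ for all other pairs $(a,z)$ with $z\in T$.

\subsection{The parity checks}

\begin{construction}\label{cons:linear}
For $a\in\cA$, define $f_a:T\times W\to\F$ by
\[ f_a(z,\cdot)=P_a(z)\big(\tfrac14H_a-g\big)+\sum_{k=1}^Mu_{a,k}(z)\,S_k-\sum_{k=1}^M\big(J_k(z)-J_{k,a}(z)\big)\widetilde S_{k,a}-\chi_a(z)\,\Psi. \]
\end{construction}

\begin{lemma}\label{lem:disjoint}
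We have $f_a(0,0)=1/4$, and the supports of the $f_a$ pairwise meet only at $(0,0)$.
\end{lemma}

\begin{proof}
We consider each $z\in T$ separately.

\emph{Case 1: $z=0$.} Here $P_a(z)=u_{a,k}(z)=1$, and the last two terms vanish. So $f_a(0,\cdot)=\frac14H_a$, and these subspaces pairwise meet only at $0$.

\emph{Case 2: $z\in J_k\setminus\{0\}$.} The roots of $z$ are $\theta_0$ and $\theta_k$. Hence $P_a(z)=0$ and $u_{a,k}(z)=1$, while $u_{a,k'}(z)=0$ for $k'\ne k$. Also $\chi_a(z)=0$. At most one color has $z\in J_{k,a}$, and for that color $f_a(z,\cdot)=S_k$. For every other color, $f_a(z,\cdot)=S_k-\widetilde S_{k,a}$, which is supported on $\widetilde S_{k,a}\setminus S_k$. These supports are pairwise disjoint.

\emph{Case 3: $z\in T'$.} The third term vanishes, so $f_a(z,\cdot)=0$ unless $a$ is active. By Claim~\ref{claim:active}, we may assume that exactly two colors $a,b$ are active, with $\chi_b(z)=1$. Since $b$ is active but not loaded, $f_b(z,\cdot)=\frac14H_b-g-\Psi$. The function $f_a(z,\cdot)$ is a linear combination of $H_a$ and the $S_k$. The two supports are disjoint by Claim~\ref{claim:move}.
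\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $q$ be the smallest power of $2$ with $q\ge\max\{N^{1/18},\,2s+M\}$, so that $N\le|G|=q^{18}$. We bound the cost of each of the four terms of Construction~\ref{cons:linear}, over all colors together. We use the fact that the index of a product of subgroups is the product of their indices.
\begin{itemize}
\item For each color, the first term is a combination of $M+1$ subgroups of index $q^2\cdot q^6$. The total cost is at most $s(M+1)q^8$.
\item By~\eqref{eq:u}, the second term is a combination of $2M$ subgroups of index $q^2\cdot q^6$ for each color, and $M$ subgroups of index $q^3\cdot q^6$ shared by all colors. The total cost is at most $2sMq^8+Mq^9$.
\item The third term has total cost at most $sM(q^4+q^5)q^3$.
\item Every translate of the fourth term is a function on $T$ times a translate of $\Psi$. The total cost is at most $|T|\cdot2(m+1)q^3=2(m+1)q^9$.
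\end{itemize}
Since $s\le q$, the family $\{f_a\}$ has cost $O_p(q^9)=O_p(\sqrt N+s^9)$. Lemma~\ref{lem:disjoint} and Observation~\ref{obs:linear} complete the proof.
\end{proof}

\section{Conclusion}

Combining parity checks in several characteristics gives codes with the $s$-DRGP and redundancy $s^2N^{o(1)}$ over every alphabet. At $s=N^{1/4}$ this lowers the exponent from the $0.714$ of~\cite{FGW17}, and the $0.646$ of~\cite{LW19}, to $1/2+o(1)$. For linear codes in odd characteristic, the lower bound $\Omega(\sqrt N)$ is tight for $2\le s\le N^{1/18}$. What remains of Question~\ref{q:main} is to determine the exponent of $s$ for general codes, and to find where the redundancy of linear codes begins to grow with $s$.

\end{document}
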